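\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\caA}{\mathcal A}
\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}
\newcommand{\caO}{\mathcal O}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfB}{\mathsf B}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfM}{\mathsf M}
\newcommand{\iu}{\mathrm i}
\newcommand{\ep}[1]{\mathrm e^{#1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\poly}{\operatorname{poly}(k)}
\newcommand{\eqN}{\stackrel{\scriptscriptstyle N}{=}}

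\title{Rational indices from the spectral gap alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study charge transport in gapped ground states of spins or fermions on the infinite square lattice. We prove that the charge pumped along a line by a process that preserves the state is rational, with a denominator bounded in terms of the gap and of local parameters. No assumption is made on the ground state degeneracy on tori, on the number of anyon types, or on Haag duality. In particular, the Hall conductance of every gapped ground state of a finite range, charge conserving Hamiltonian is a rational multiple of $e^2/h$. The proof shows that an irrational index would let a string transmit more information than the entanglement of a gapped state allows.
\end{abstract}

\maketitle

\section{Introduction}

The Hall conductance of a two-dimensional insulator is observed to be a rational multiple of $e^2/h$. Laughlin identified it with the charge pumped by the insertion of a flux quantum~\cite{Laughlin}, and fractional values have long been attributed to a degeneracy of the ground state on a torus~\cite{NTW}. For interacting lattice systems, integer quantization is a theorem if the ground state on the torus is unique~\cite{HM,BBDF1}, or if the state in the plane is invertible~\cite{KS}.

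The fractional case is the subject of the index theorem of Bachmann, Bols, De Roeck and Fraas~\cite{BBDF}. Consider a gapped system of size $L$ whose ground state space has a dimension $p$ that does not depend on $L$. They prove that the charge transported by a locality-preserving, charge conserving symmetry of this space lies in $\frac1p\bbZ$, up to $\caO(L^{-\infty})$. Rationality comes from the hypothesis that $p$ stays finite. The later general results, which are set in the plane, have a hypothesis of the same kind. Bachmann, Corbelli, Fraas and Ogata~\cite{BCFO} assume approximate Haag duality and finitely many superselection sectors. Drouot~\cite{Drouot} assumes that there are finitely many anyon types in Kitaev's sense. On the torus, Cheng and Li~\cite{CL} recently proved a storage bound which implies that $p$ is bounded, provided that the ground state space is an exact quantum code whose distance is proportional to~$L$.

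In this paper we remove the finiteness hypothesis in two dimensions. The input is a gapped ground state in the plane, and a charge conserving process, localized near a line, that returns the state to itself. We prove that the transported charge lies in $\frac1q\bbZ$, where $q$ is fixed by local parameters. For the Hall conductance, $q$ depends only on the on-site dimension, the size of the charges, the range and strength of the interaction, and the gap. We also obtain asymptotic quantization on tori with arbitrary degeneracy.

The idea is as follows. Truncated to a string of width $w$, the process can be repeated almost $\ep{w}$ times before the errors matter. If the index is not close to a fraction of small denominator, the number of repetitions can be read off a ring around one end of the string. Almost $w$ bits then pass through a region in which the state looks like the ground state. We show that the gap allows only $w\,\ep{-c\sqrt{\log w}}$ bits.

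This last step needs entropy bounds close to an area law. The two-dimensional area law of~\cite{OAI} is stated for unique ground states of finite planar systems. We cannot apply it, since a gapped state of the plane is not known to be a limit of such states, and a Hall insulator is expected to have gapless edges. We therefore prove the bounds that we need. The strategy is that of~\cite{OAI}, but its central estimate is replaced by a short argument that writes imaginary time evolution as an average of unitary evolutions. Section~\ref{sec:entropy} lists what is borrowed.

Our theorem does not contain all of~\cite{BBDF}. It is two-dimensional, it requires almost exponential rather than superpolynomial tails, and it does not cover translations. In particular, we do not prove that the filling factor of a gapped state in the plane is rational. The value of $q$ given by the proof is very large.

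\section{Setting}

We equip $\bbZ^2$ with the $\ell^\infty$ distance. We write $B(x,\rho)$ for closed balls and $X_{(\rho)}$ for the set of sites within distance $\rho$ of $X$. Each site carries $\mathbb C^n$. The quasi-local algebra is $\caA$, the subalgebra supported in $X$ is $\caA_X$, and $\bbE_X:\caA\to\caA_X$ is the trace-preserving conditional expectation. The text is written for spins. The changes for fermions are in Appendix~\ref{app:fermions}.

\subsection{Hamiltonian}
The Hamiltonian is a formal sum $H=\sum_x h_x$ of self-adjoint terms $h_x\in\caA_{B(x,R_H)}$ with $\|h_x\|\le m_H$, where $R_H\ge1$ is an integer. It generates a dynamics $\tau_t$. Translation invariance is not assumed.

\subsection{Charge}
The charges $q_x\in\caA_{\{x\}}$ are self-adjoint, have integer spectrum, and satisfy $\|q_x\|\le m_Q$. We set $Q_X=\sum_{x\in X}q_x$. For infinite $X$ this is only used in commutators. An observable is \emph{neutral} if it is invariant under the automorphisms generated by $Q_{\bbZ^2}$. All $h_x$ are neutral. We shall measure the transport of charge into the half-plane $\Gamma=\{x_1>0\}$.

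\subsection{Entropy}
For a state $\rho$ and a finite set $X$, let $S_\rho(X)$ be the von Neumann entropy of the restriction to $X$. Conditional entropy and mutual information are denoted by $S(\cdot|\cdot)$ and $I(\cdot:\cdot)$. We put
\[
\mu_\rho(X,L):=S_\rho(X)+S_\rho(X_{(L)})-S_\rho(X_{(L)}\setminus X).
\]
In any purification, this is the mutual information between $X$ and everything outside $X_{(L)}$. It is therefore non-increasing in $L$ and at most $2S_\rho(X)$. We freely use strong subadditivity, its consequences $|S(X|E)|\le S(X)$ and $S(X|E)+S(X|E')\ge0$ for disjoint $X,E,E'$, and Fannes' continuity bound.

\section{The index theorem}

\begin{assumption}[Gap]\label{ass:gap}
There are a state $\omega$ and $\gamma>0$ such that, for all local~$A$,
\[
\omega(A^*[H,A])\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).
\]
\end{assumption}

We work in the GNS representation, with cyclic vector $\Omega$. There the Hamiltonian satisfies $H\Omega=0$ and $H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$. Entropies without a subscript refer to $\omega$. Let $s(r)$ be the supremum of $S(X)$ over rectangles $X$ with sides at most $r$. The following consequence of the gap is proved in Section~\ref{sec:entropy}.

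\begin{prop}\label{prop:entropy}
There are $c,C,\eta>0$, depending only on $n,R_H,m_H,\gamma$, such that for all $r\ge C$ and all rectangles $X$ with sides at most $r$,
\[
s(r)\le r(\log r)^C,\qquad \mu(X,\lfloor r^{1-\eta}\rfloor)\le r\,\ep{-c\sqrt{\log r}}.
\]
\end{prop}

The process that transports charge is generated by $\sum_{x\in\bbZ}g_x(s)$, $s\in[0,1]$, where the $g_x(s)\in\caA$ are self-adjoint, neutral and norm continuous in $s$. We identify $x\in\bbZ$ with the site $(x,0)$. The corresponding automorphisms solve
\[
\partial_s\alpha_s(A)=\alpha_s\Big(\sum_x\iu[g_x(s),A]\Big),\qquad\alpha_0=\mathrm{id},
\]
and we write $\alpha=\alpha_1$.

\begin{assumption}[Pump]\label{ass:pump}
We have $\omega\circ\alpha=\omega$. There are $m_g$ and $b\ge3$ such that $\|g_x(s)\|\le m_g$ and
\begin{equation}\label{tails}
\|g_x(s)-\bbE_{B(x,\rho)}g_x(s)\|\le m_g\,\ep{-\rho/(\log\rho)^b}\qquad(\rho\ge2).
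\end{equation}
\end{assumption}

The current into $\Gamma$ is $j(s)=\sum_x\iu[g_x(s),Q_\Gamma]$. To see that the sum converges, expand $g_x$ as a telescoping sum of the operators $\bbE_{B(x,\rho)}g_x$. These are neutral, so they commute with $Q_\Gamma$ unless the ball meets both $\Gamma$ and its complement. The index is the expected transported charge,
\[
\Ind_\omega(\alpha):=\int_0^1\omega\big(\alpha_s(j(s))\big)\dd s.
\]
Formally it equals $\omega(\alpha(Q_\Gamma)-Q_\Gamma)$, so it is the planar version of the index of~\cite{BBDF}.

\begin{thm}\label{thm:index}
There is a positive integer $q$, depending only on $n,R_H,m_H,m_Q,\gamma$ and $m_g,b$, such that Assumptions~\ref{ass:gap} and~\ref{ass:pump} imply
\[
\Ind_\omega(\alpha)\in\tfrac1q\bbZ.
\]
\end{thm}

Flux insertion is a pump for every gapped ground state. This gives the following result on the Hall conductance $\sigma$, whose definition is recalled in Section~\ref{sec:hall}.

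\begin{cor}\label{cor:hall}
There is a positive integer $q$, depending only on $n,R_H,m_H,m_Q,\gamma$, such that Assumption~\ref{ass:gap} implies $2\pi\sigma\in\frac1q\bbZ$.
\end{cor}

\section{Proof of Theorem~\ref{thm:index}}\label{sec:proof}

Constants in this section depend only on the parameters listed in the theorem. Let $w$ be a large integer, and set
\[
N=N_w:=\big\lceil\ep{w/(\log w)^{b+1}}\big\rceil,\qquad D:=N^2.
\]
We write $\eqN$ for equality up to $\caO(N^{-\infty})$ in norm. The right side of~\eqref{tails} is $\caO(N^{-\infty})$ at $\rho=w/2$.

\subsection{Preliminaries}
By~\cite{BMNS} there is an even $f\ge0$ with $\int f=1$, whose Fourier transform vanishes outside $(-\gamma,\gamma)$, and with $f(t)\le C\ep{-ct/(\log t)^2}$ for $t\ge2$. Let $W$ be the odd function equal to $\int_t^\infty f$ for $t>0$. For $A\in\caA_{B(x,R_H)}$ and $F\in\{f,W\}$, the Lieb-Robinson bound gives
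\begin{equation}\label{filter}
\Big\|(\mathrm{id}-\bbE_{B(x,\rho)})\int F(t)\tau_t(A)\dd t\Big\|\le C\|A\|\ep{-c\rho/(\log\rho)^2}.
\end{equation}
As in~\cite{HW,BBDF1}, we dress the charge of a finite set $Y$ by
\begin{equation}\label{K}
K_Y:=-\sum_x\int W(t)\,\tau_t(\iu[h_x,Q_Y])\dd t.
\end{equation}
Only terms near the boundary of $Y$ contribute. Integration by parts shows that $Q_Y-K_Y=\int f(t)\tau_t(Q_Y)\dd t$, and hence
\begin{equation}\label{dressed}
(Q_Y-K_Y)\Omega=\omega(Q_Y)\Omega.
\end{equation}

Next we cut a finite string out of the pump. Let $g'_x=\bbE_{B(x,w/2)}g_x$, and let $V(s)$ solve $\iu\partial_sV(s)=\sum_{|x|\le D}g'_x(s)V(s)$ with $V(0)=1$. The unitary $V=V(1)$ is supported in
\[
\Sigma:=[-D-w,D+w)\times[-w,w).
\]
Put $\beta_s(A)=V(s)^*AV(s)$. We extend the generators periodically in $s$, so that $\alpha_j=\alpha^j$ and $\beta_j(A)=V^{-j}AV^j$ for integers $j\ge0$.

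\begin{lemma}\label{lem:trunc}
Let $\|A\|\le1$.
\begin{enumerate}
\item If $A\in\caA_{B(0,N)}$ and $0\le s\le N$, then $\alpha_s(A)\eqN\beta_s(A)$.
\item If $A\in\caA_{B(0,4w)}$ and $0\le s\le1$, then $\alpha_s(A)\eqN\bbE_{B(0,N)}\alpha_s(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A'=\beta_{s'}^{-1}\beta_s(A)$. By Duhamel's formula, $\|\alpha_s(A)-\beta_s(A)\|$ is at most
\[
\int_0^s\Big(2\sum_{|x|\le D}\|g_x(s')-g'_x(s')\|+\sum_{|x|>D}\|[g_x(s'),A']\|\Big)\dd s'.
\]
The first sum is $\caO(N^{-\infty})$. Each $g'_x$ has diameter at most $w$ and overlaps at most $2w$ others. The Lieb-Robinson bound therefore gives $\|[B,A']\|\le CN^3\|B\|\ep{Cws-\rho/w}$ if $B$ is at distance $\rho$ from the support of $A$. For $|x|>D$, apply this to $B=\bbE_{B(x,|x|/2)}g_x$ and bound the remainder by~\eqref{tails}. Since $D\gg w^2N$, the second sum is also $\caO(N^{-\infty})$. This proves~(1). The same commutator bound with $s\le1$ localizes $\beta_s(A)$ in $B(0,N)$, and (2) follows from~(1).
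\end{proof}

The second lemma bounds the information that a string can deliver to a region that it crosses once. It adapts the argument of Bravyi, Poulin and Terhal~\cite{BPT}, see also~\cite{Haah}. Let $1\le L\le w$. Consider the three adjacent squares
\[
X_i=[(2i-1)w,(2i+1)w)\times[-w,w),\qquad i=-1,0,1,
\]
and the union of four small rectangles at the corners of $X_0$,
\[
Z=\big([-w-L,-w+L)\cup[w-L,w+L)\big)\times\big([-w-L,-w)\cup[w,w+L)\big).
\]

\begin{lemma}\label{lem:info}
Let a classical register $\sfC$ label finitely many states that coincide outside $\Sigma$, and let $\bar\rho$ be their average. Let $R$ be a finite set with $R\cap\Sigma_{(w)}\subset[-w,w)\times\bbZ$. Then
\[
I(\sfC:R)\le\sum_{i=-1}^1\mu_{\bar\rho}(X_i,L)+2S_{\bar\rho}(Z).
\]
\end{lemma}
\begin{proof}
Let $X$ be one of the squares and $X'=X_{(L)}\setminus X$ its collar, so that $\mu_{\bar\rho}(X,L)=S(X)+S(X|X')$. Let $E$ be a set disjoint from $X$. We claim that
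\[
I(\sfC:X|E)=S(X|E)-S(X|E\sfC)\le\mu_{\bar\rho}(X,L)
\]
if either $E\cap X'=\emptyset$ or $E\supset X'$. In the first case, $S(X|E)\le S(X)$ and $-S(X|E\sfC)\le S(X|X')$. In the second, $S(X|E)\le S(X|X')$ and $-S(X|E\sfC)\le S(X)$.

The set
\[
E_0=\big(R\cup(X_0)_{(L)}\big)\setminus(X_{-1}\cup X_0\cup X_1\cup Z)
\]
avoids $\Sigma$, so $I(\sfC:E_0)=0$. It also avoids $(X_{\pm1})_{(L)}$. We adjoin $X_{-1}$, $X_1$, $Z$, $X_0$ to $E_0$, in this order, and use the chain rule. The first case of the claim applies to $X_{\pm1}$ and the second to $X_0$, while $Z$ contributes at most $2S(Z)$. The resulting set contains $R$.
\end{proof}

\subsection{The main argument}
Let $\kappa=\Ind_\omega(\alpha)$. The box $Y=[1,2D]\times[-D,D]$ contains exactly one end of the string. Let $R$ be the ring of sites within distance $3w/4$ of both $Y$ and its complement. It satisfies the condition of Lemma~\ref{lem:info}. Let $K'\in\caA_R$ be obtained from~\eqref{K} by applying $\bbE_{B(x,w/2)}$ to the term labelled $x$, and put
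\[
\overline Q:=Q_Y-K'-\omega(Q_Y).
\]
By~\eqref{filter} and~\eqref{dressed}, $\overline Q\Omega\eqN0$. Since $Q_{Y\setminus R}$ has integer spectrum and commutes with $\caA_R$,
\begin{equation}\label{loop}
\ep{2\pi\iu\overline Q}\in\caA_R.
\end{equation}
This is the loop operator used to detect fractional charge in~\cite{BBDF2,KS}. We first show that
\begin{equation}\label{eigen}
\overline Q\,V^j\Omega\eqN j\kappa\,V^j\Omega\qquad(0\le j\le N).
\end{equation}

The operator $g'_x$ commutes with $\overline Q$ unless its support meets $R$. Hence
\[
\sum_x\iu[g_x(s),\overline Q]\eqN J_-(s)+J_+(s),\qquad J_-(s):=\sum_{|x|\le D}\iu[g'_x(s),\overline Q],
\]
where $J_-$ and $J_+$ are self-adjoint, have norms polynomial in $w$, and are supported within distance $4w$ of $(0,0)$ and $(2D,0)$ respectively. Let $T_\pm=\int_0^1\alpha_s(J_\pm(s))\dd s$. Using Lemma~\ref{lem:trunc}(1) for the second relation, we have
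\[
\alpha(\overline Q)-\overline Q\eqN T_-+T_+,\qquad V^*\overline QV-\overline Q\eqN T_-.
\]
Invariance of $\omega$ gives $\|\alpha(\overline Q)\Omega\|=\|\overline Q\Omega\|$, so that $T_-\Omega\eqN-T_+\Omega$. By Lemma~\ref{lem:trunc}(2) and its translate, $T_\pm$ are supported within distance $N$ of their respective points, up to $\caO(N^{-\infty})$. Exponential clustering in gapped ground states~\cite{HK,NS} now yields
\[
\omega(T_-^2)-\omega(T_-)^2\eqN-\omega(T_-T_+)+\omega(T_-)\omega(T_+)\eqN0.
\]

It remains to identify $\omega(T_-)$. The contribution of $Q_Y$ to $J_-(s)$ is $\eqN j(s)$ by~\eqref{tails}. Let $K''\in\caA_{B(0,4w)}$ be the sum of those terms of $K'$ that meet $\Sigma$. The contribution of $K'$ to $T_-$ is $\eqN K''-\beta_1(K'')\eqN K''-\alpha(K'')$, and the last operator has zero expectation. Therefore $T_-\Omega\eqN\kappa\Omega$. By invariance, the same holds for each $\alpha^i(T_-)$, with the same error. Finally, Lemma~\ref{lem:trunc} gives
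\[
V^{-j}\overline QV^j-\overline Q\eqN\sum_{i=0}^{j-1}\beta_i(T_-)\eqN\sum_{i=0}^{j-1}\alpha^i(T_-).
\]
Applying this to $\Omega$ proves~\eqref{eigen}.

We now claim that for all $w$ above a constant $w_0$, there are integers $p_w,q_w$ with
\begin{equation}\label{approx}
1\le q_w\le N_w^{1/4},\qquad|q_w\kappa-p_w|\le N_w^{-1}.
\end{equation}
Suppose not, and let $M=\lfloor N^{1/4}\rfloor$. The numbers $j\kappa$, $0\le j<M$, are then more than $1/N$ apart modulo $1$. Let $\sfC$ hold a uniformly random such $j$, and prepare the state $V^j\Omega$. By~\eqref{eigen} and Chebyshev's inequality, a measurement of~\eqref{loop} determines $j$ with error probability $\caO(N^{-\infty})$. Fano's inequality and data processing give
\begin{equation}\label{lower}
I(\sfC:R)\ge\log M-1\ge\frac{w}{5(\log w)^{b+1}}.
\end{equation}

On the other hand, the states $V^j\Omega$ coincide outside $\Sigma$. On $B(0,4w)$ they are within $\caO(N^{-\infty})$ of $\omega$ in norm, by Lemma~\ref{lem:trunc}(1) and $\omega\circ\alpha^j=\omega$. We may thus replace $\bar\rho$ by $\omega$ in Lemma~\ref{lem:info}, with a bounded error. With $L=\lfloor(2w)^{1-\eta}\rfloor$, Proposition~\ref{prop:entropy} gives
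\[
I(\sfC:R)\le 6w\,\ep{-c\sqrt{\log w}}+16s(L)+C\le Cw\,\ep{-c\sqrt{\log w}}.
\]
This contradicts~\eqref{lower} for large $w$, and~\eqref{approx} follows.

Increasing $w_0$ if necessary, we have $N_w\le N_{w+1}\le3N_w$ and
\[
\Big|\frac{p_w}{q_w}-\frac{p_{w+1}}{q_{w+1}}\Big|\le\frac2{N_w}<\frac1{q_wq_{w+1}}\qquad(w\ge w_0).
\]
All these fractions are therefore equal. They converge to $\kappa$, so $\kappa=p_{w_0}/q_{w_0}$. The theorem holds with $q=N_{w_0}!$. \qed

\section{The Hall conductance}\label{sec:hall}

\subsection{The plane}
Let $\Upsilon=\{x_2>0\}$. For $x\in\bbZ$, put
\[
k_x=-\sum_{y\in\bbZ}\int W(t)\,\tau_t(\iu[h_{(x,y)},Q_\Upsilon])\dd t,
\]
where only $|y|\le R_H$ contributes. The Hall conductance is given by the Kubo formula
\begin{equation}\label{kubo}
\sigma=\sum_x\omega(\iu[Q_\Gamma,k_x]).
\end{equation}
Up to the sign convention, this is the quantity studied in~\cite{KS,BCFO,Drouot}, see in particular \cite[Proposition~2.4]{Drouot}.

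\begin{proof}[Proof of Corollary~\ref{cor:hall}]
Let $\varrho_\phi$ be the on-site automorphisms generated by $Q_\Upsilon$, and let $g_x(s)=-2\pi\varrho_{2\pi s}(k_x)$. These operators are neutral. By~\eqref{filter} they satisfy~\eqref{tails} with $b=3$ and with $m_g$ depending only on the parameters of the corollary. Differentiation shows that $\alpha_s\circ\varrho_{2\pi s}$ is the flow generated by the dressed charge $2\pi(Q_\Upsilon-\sum_xk_x)$. This flow leaves $\omega$ invariant, by~\eqref{dressed} with $Y\uparrow\Upsilon$, see~\cite{KS,BCFO}. Since $\varrho_{2\pi}=\mathrm{id}$, Assumption~\ref{ass:pump} holds. Moreover $j(s)=2\pi\varrho_{2\pi s}(\sum_x\iu[Q_\Gamma,k_x])$, so $\omega(\alpha_s(j(s)))=2\pi\sigma$ for every $s$. Hence $\Ind_\omega(\alpha)=2\pi\sigma$.
\end{proof}

\subsection{Tori with unbounded degeneracy}
Consider charge conserving Hamiltonians on $(\bbZ/L\bbZ)^2$ with fixed $n,R_H,m_H,m_Q$. Let $P$ be a spectral projection onto the bottom of the spectrum, of any rank, separated from the rest by a gap $\gamma$. Let $\langle A\rangle_P=\Tr(PA)/\Tr P$. Define $\sigma_L$ by~\eqref{kubo} in this state, with half-tori in place of half-planes, keeping the terms $h_{(x,y)}$ within distance $L/8$ of the origin.

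\begin{cor}
Assume that $\|PAP-\langle A\rangle_PP\|\to0$ as $L\to\infty$ for each fixed local $A$. Then $\dist(2\pi\sigma_L,\frac1q\bbZ)\to0$, with $q$ as in Corollary~\ref{cor:hall}.
\end{cor}
\begin{proof}
Every subsequence has a further subsequence along which all $h_x$, all $q_x$ and all local expectations converge. If $\Psi$ is a lowest eigenvector, then
\[
\langle\Psi,A^*[H,A]\Psi\rangle\ge\gamma\big(\|A\Psi\|^2-\|PA\Psi\|^2\big).
\]
By the hypothesis, the limit state therefore satisfies Assumption~\ref{ass:gap}. The estimate~\eqref{filter} is uniform in $L$, so $\sigma_L$ converges along the subsequence to the Hall conductance of that state.
\end{proof}

\section{Entanglement across a collar}\label{sec:entropy}

We prove Proposition~\ref{prop:entropy}. Constants now depend only on $n,R_H,m_H,\gamma$, and $r$ is large. The following ideas are taken from~\cite{OAI}: a first bound from weighted nested contours; the decomposition of $H$ into positive terms; the encoding of entropies by operators on symmetric powers, with partitions that move through a collar; and the use of an auxiliary entangled pair together with a count of excited copies. Lemma~\ref{lem:cool} takes the place of the operator means, de Finetti measures and randomized schedule of that paper.

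\subsection{Preliminaries}
Fix a rectangle $X$ with sides at most $2r$. The sets $\{x:\dist(x,X)=i\}$ are called layers. Let $\Lambda=X_{(Cr)}$ be so large that the sets considered below lie well inside it. The GNS space contains the finite-dimensional subspace
\[
\caK:=\caA_\Lambda\Omega=\caH_\Lambda\otimes\caH_{\rm ext},\qquad\dim\caH_{\rm ext}\le\dim\caH_\Lambda.
\]
We treat $\caH_{\rm ext}$ as one more site, beyond all layers. The projection onto $\caK$ commutes with $\caA_\Lambda$. The compression of $H$ to $\caK$, again denoted by $H$, has the unique ground state $\Omega$ and a gap at least $\gamma$. It is the sum of the $h_x$ supported in $\Lambda$ and of one term acting on $\caH_{\rm ext}$ and the outermost $2R_H$ layers of $\Lambda$.

We say that a set $Z$ \emph{splits} an operator if the support meets both $Z$ and its complement. By expansion in matrix units, an operator $A$ supported on $u$ sites can be written across any cut as
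\begin{equation}\label{schmidt}
A=\sum_{l=1}^{\nu}A_l\otimes B_l,\qquad\|A_l\|\|B_l\|\le\|A\|,\qquad\nu\le n^{2u}.
\end{equation}
The first lemma is a weak form of estimates in~\cite{AHS,OAI}.

\begin{lemma}\label{lem:var}
Let $Z$ split $\nu_Z$ of the $h_x$, and let $\xi>0$. There is a projection $\Pi\in\caA_Z$ of rank at most $\ep{S(Z)+\xi}$ with $\|(1-\Pi)\Omega\|^2\le C\nu_Z/\xi^2$.
\end{lemma}
\begin{proof}
Let $\rho$ be the marginal on $Z$, with powers and logarithm taken on its support. Put $e(z)=\langle\rho^{-\bar z}\Omega,H\rho^z\Omega\rangle$. On $\Omega$, $\rho^z$ acts like the same power of the complementary marginal, so unsplit terms of $H$ contribute a constant. By~\eqref{schmidt}, a split term contributes a bounded number of expressions $\Tr(\rho^{1/2-z}A_l\rho^{1/2+z}B_l^{T})$. By H\"older's inequality these are bounded for $|\operatorname{Re}z|\le\frac12$. Hence $|e''(0)|\le C\nu_Z$. Since $H\Omega=0$,
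\[
-\tfrac12e''(0)=\langle(\log\rho)\Omega,H(\log\rho)\Omega\rangle\ge\gamma\operatorname{Var}_\rho(\log\rho).
\]
Take $\Pi=1(\rho\ge\ep{-S(Z)-\xi})$ and use Chebyshev's inequality.
\end{proof}

We shall use $k$ copies of the finite system, and let $k\to\infty$ with everything else fixed. A factor that is polynomially bounded in this limit is written $\poly$. The symmetric subspace is $\Sym^k$, and $\underline A=\sum_{i=1}^kA^{(i)}$ is the sum of the copies of an operator $A$. For a subsystem $Z$, let
\[
\Theta_Z:=\int\rho^{\otimes k}\dd\rho,
\]
where $\mathrm d\rho$ is the normalized Lebesgue measure on the density matrices of $Z$. For a partition of the system into $P,Y,F$, put $M(P,F):=\Theta_P^{-1}\Theta_Y\Theta_F^{-1}$. The next lemma is proved in Appendix~\ref{app:copies}.

\begin{lemma}\label{lem:copies}\leavevmode
\begin{enumerate}
\item $\Theta_Z$ is positive definite. It commutes with the permutations of the copies, and with every permutation-invariant operator on the copies of $Z$. On $\Sym^k$, $\Theta_Z$ and $\Theta_{Z'}$ commute if $Z,Z'$ are nested, are disjoint, or cover the system.
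\item For a unit vector $\chi\in\Sym^k$, $-\langle\chi,\log\Theta_Z\,\chi\rangle=S_\chi(Z)+\caO(\log k)$, where $S_\chi(Z)$ is the entropy of all $k$ copies of $Z$.
\item In a state $\psi^{\otimes k}$, $-k^{-1}\log\Theta_Z$ tends to $S_\psi(Z)$ in probability. If $\psi$ has Schmidt rank at most $D$ across $Z$, then $\psi^{\otimes k}$ lies in the spectral subspace $\Theta_Z^{-1}\le\poly D^k$.
\item If $P'\subset P$ and $F'\subset F$, then $M(P',F')\le\poly M(P,F)$.
\item Let $P,Y$ be disjoint, let $A$ have the form~\eqref{schmidt} with $A_l$ acting on $P$ and $B_l$ on $Y$, and let $\Xi$ be $\Theta_P^{-1}\Theta_Y$ or $\Theta_P^{-1}$. For $k$ large, independently of $A$,
\[
\|\Xi^z\underline A\,\Xi^{-z}\|\le2k\|A\|\,\nu^{2|\operatorname{Re}z|}\qquad(|\operatorname{Re}z|\le\tfrac12).
\]
\end{enumerate}
\end{lemma}

\subsection{A bound below the volume}

\begin{lemma}\label{lem:sub}
There is $\eta\in(0,\frac1{20}]$ such that $s(r)\le Cr^{2-10\eta}$.
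\end{lemma}
\begin{proof}
Let $X$ have sides at most $r$. For an integer $\lambda$ to be chosen and $r\le j\le\lambda r$, let $Z_j=X_{(3R_Hj)}$. Choose weights $a_j$ proportional to $1/j$ with $\sum a_j=8$, and put $\sfM=\prod_j\Theta_{Z_j}^{-a_j}$.

Each $h_x$ is split by at most one $Z_j$. If there is none, $\underline{h_x}$ commutes with $\sfM$. Otherwise, $\sfM^{1/2}\underline{h_x}\sfM^{-1/2}=F(a_j/2)$, where $F(z)=\Theta_{Z_j}^{-z}\underline{h_x}\Theta_{Z_j}^z$. Its self-adjoint part is
\[
\tfrac12\big(F(a_j/2)+F(-a_j/2)\big)=\underline{h_x}+\caO(ka_j^2),
\]
by Lemma~\ref{lem:copies}(5) and Cauchy's estimate. The set $Z_j$ splits at most $Cj$ terms, and $\sum ja_j^2\le64/\log\lambda$. We can thus fix $\lambda$ so that the self-adjoint part of $\sfM^{1/2}\underline H\sfM^{-1/2}$ is at least $-k\gamma/2$. Then
\begin{equation}\label{cool0}
\|\sfM^{1/2}(\ep{-tH})^{\otimes k}\sfM^{-1/2}\|\le\ep{k\gamma t/2}\qquad(t\ge0).
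\end{equation}

Apply Lemma~\ref{lem:var} with $\xi=Cr^{3/2}$ to $X$ and to each $Z_j\setminus X$. This gives projections $\Pi$ and $\Pi_j$. For $C$ large, $\psi'=\Pi_r\Pi_{r+1}\cdots\Pi_{\lambda r}\Omega$ satisfies $\|\Pi\psi'-\Omega\|\le\frac12$. Decompose $\Pi$ into minimal projections of $\caA_X$. For one of them, $\pi$, the vector $\psi=\pi\psi'$ satisfies
\[
|\langle\Omega,\psi\rangle|\ge\ep{-u},\qquad u:=S(X)+\xi+1.
\]
No operator applied after $\Pi_j$ is split by $Z_j\setminus X$, and $\psi$ is a product across $X$. So $\psi$ has Schmidt rank at most $\ep{S(Z_j\setminus X)+\xi}$ across $Z_j$.

Take $t=2u/\gamma$. The vector $\ep{-tH}\psi$ has norm at least $\ep{-u}$, and its normalization is within $2\ep{-u}$ of $\Omega$ up to a phase. Apply~\eqref{cool0} to $\sfM^{1/2}\psi^{\otimes k}$. Use Jensen's inequality and Lemma~\ref{lem:copies}(2) on the left, and Lemma~\ref{lem:copies}(3) on the right. As $k\to\infty$ we obtain
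\[
-2u+\sum_ja_jS(Z_j)\le2u+\sum_ja_j\big(S(Z_j\setminus X)+\xi\big)+C.
\]
Hence $S(X|Z_j\setminus X)\le\frac12S(X)+Cr^{3/2}$ for some $j$.

Let $\lambda'=6R_H\lambda+3$. A grid cuts any rectangle with sides at most $\lambda'r$ into at most $\lambda'^2$ rectangles with sides at most $r$. If there are exactly $\lambda'^2$ of them, let $X$ be the central one. All $Z_j$ then lie in the large rectangle. In either case, strong subadditivity gives
\[
s(\lambda'r)\le(\lambda'^2-\tfrac12)s(r)+Cr^{3/2},
\]
and the lemma follows by iteration.
\end{proof}

\subsection{Imaginary time evolution}
From now on, set
\[
J=\lceil\ep{\sqrt{\log r}}\rceil,\qquad\ell=\lceil(\log r)^2\rceil,\qquad a=(2\ell+1)^{-2},\qquad t=r^{2-8\eta}.
\]
Let $m\ge r^{1-2\eta}$ be an integer with $L:=10Jm\le r$.

We first replace $H$ by a sum of positive terms. Following~\cite{Kitaev,OAI}, let $\tilde h_x=\int f(s)\tau_s(h_x)\dd s-\omega(h_x)$, so that $\tilde h_x\Omega=0$. For local $A$,
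\[
\sum_x\langle A\Omega,\tilde h_xA\Omega\rangle=\int f(s)\,\omega\big(\tau_{-s}(A)^*[H,\tau_{-s}(A)]\big)\dd s=\langle A\Omega,HA\Omega\rangle.
\]
Since $\||A|-|B|\|\le\|A^2-B^2\|^{1/2}$ for self-adjoint $A,B$, the operators $|\tilde h_x|$ have tails as in~\eqref{filter}. They also annihilate $\Omega$. The compression of $\sum_x|\tilde h_x|$ to $\caK$ therefore converges, annihilates $\Omega$ and dominates $H$.

For $x\in X_{(2L)}$, replace $|\tilde h_x|$ by $p_x=\bbE_{B(x,\ell)}|\tilde h_x|$. For the other $x$, apply $\bbE_{\bbZ^2\setminus X_{(L)}}$ instead. The total change is $\caO(r^{-\infty})$. We obtain an operator on $\caK$,
\[
G=\sum_{x\in X_{(2L)}}p_x+p_\infty,
\]
where $0\le p_x\le C$, and $p_\infty\ge0$ acts outside $X_{(L)}$. It has a unique ground state $\Omega'=\Omega+\caO(r^{-\infty})$, with eigenvalue $\caO(r^{-\infty})$, and $G\ge\gamma/2$ on the orthogonal complement of $\Omega'$.

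Add two finite-dimensional ancillas $\sfA,\sfB$, on which $G$ acts trivially. Let $P_i=X_{(i)}\cup\sfA$, and let $F_i$ be its complement, which contains $\sfB$. We divide the collar into $J$ bands starting at the layers $b_g=8gm$. For $0\le u\le3m$, define on $\Sym^k$
\[
\sfM_u:=\prod_{g=1}^JM(P_{b_g+u},F_{b_g+7m-u})^a.
\]
Each band has an inner and an outer cut, and these move apart as $u$ decreases. Factors belonging to different bands commute, even for different values of $u$, by Lemma~\ref{lem:copies}(1). Lemma~\ref{lem:copies}(4) and the operator monotonicity of $x\mapsto x^a$, applied to one band at a time, give
\begin{equation}\label{mono}
\sfM_{u'}\le\poly\,\sfM_u\qquad(u'\le u).
\end{equation}

\begin{lemma}\label{lem:cool}
For large $r$ and all sufficiently large $k$,
\[
\big\|\sfM_0^{1/2}(\ep{-tG})^{\otimes k}\,\sfM_{3m}^{-1/2}\big\|\le\ep{k}.
\]
\end{lemma}
\begin{proof}
We write $(\ep{-tG})^{\otimes k}$ as an average of unitary evolutions. Each of them is very slow near a family of cuts, and the cuts recede faster than information can follow.

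Define the depth $u(x)$ of a site in layer $y$ as $y-b_g$ if $b_g<y\le b_g+3m$, and as $b_g+7m-y$ if $b_g+4m<y\le b_g+7m$. All other labels, including $\infty$, have depth $0$. Let $d=\ell^2$, $\nu_*=\lfloor m/d\rfloor$ and $\Delta=t/\nu_*$. For $0\le\nu<\nu_*$ and $|z|<1$, put
\[
\phi_{x,\nu}=\frac{2\pi(u(x)+\nu d)}m,\qquad
U_\nu(z)=\exp\Big(-\Delta\sum_x\frac{1-z\ep{-\iu\phi_{x,\nu}}}{1+z\ep{-\iu\phi_{x,\nu}}}\,p_x\Big),
\]
where the sum includes $x=\infty$. Let $U=U_{\nu_*-1}\cdots U_0$. The coefficients of the $p_x$ have positive real part, so $U$ is an analytic family of contractions, and $U(0)=\ep{-tG}$. It extends continuously to the unit circle, apart from finitely many points. The mean value property and dominated convergence give
\begin{equation}\label{cauchy}
(\ep{-tG})^{\otimes k}=\int_0^{2\pi}U(\ep{\iu\theta})^{\otimes k}\,\frac{\mathrm d\theta}{2\pi}.
\end{equation}

Fix a non-exceptional $\theta$. Then $U_\nu(\ep{\iu\theta})=\ep{\iu\Delta A}$, where
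\[
A=\sum_xc_xp_x,\qquad c_x=\tan\frac{\theta-\phi_{x,\nu}}2.
\]
Choose an integer $u_0\in[\frac32m,\frac52m+1]$ such that $2\pi u_0/m$ is within $2\pi/m$ of $\theta$ modulo $2\pi$. Let $u_\nu=u_0-\nu d$. We claim that
\begin{equation}\label{step}
\big\|\sfM_{u_{\nu+1}}^{1/2}(\ep{\iu\Delta A})^{\otimes k}\,\sfM_{u_\nu}^{-1/2}\big\|\le\poly\,\ep{k\,\caO(r^{-\infty})},
\end{equation}
uniformly in $\theta$. Multiplying these bounds and using~\eqref{mono} at both ends proves the lemma, by~\eqref{cauchy}.

Around each cut of $\sfM_{u_\nu}$, consider the strip made of the $d$ layers on either side. If $p_x$ meets a strip, then $|u(x)-u_\nu|\le2d$, and hence $|c_x|\le Cd/m$. Let $B$ be the sum of those $c_xp_x$ that are contained in a strip. Write $\ep{\iu sA}=\ep{\iu sB}\widetilde U(s)$, so that $\widetilde U$ is generated by
\[
\widetilde A(s)=\ep{-\iu sB}(A-B)\ep{\iu sB}.
\]
A term of $A-B$ that meets no strip commutes with $B$ and is not split by any cut.

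For each of the at most $Cr^2$ remaining terms, we expand the conjugation into self-adjoint nested commutators of the $p_x$. A commutator of order $j$ is supported on a connected union of $j+1$ balls, hence on at most $(j+1)/a$ sites. Each site lies in $1/a$ balls, so there are at most $j!\,a^{-2j}$ commutators of order $j$. Including the factor $s^j/j!$, their norms add up, for $s\le\Delta$, to at most $C\vartheta^j$, where
\[
\vartheta=Ca^{-2}\frac dm\Delta\le Ca^{-2}d^2\frac t{m^2}\le r^{-\eta}.
\]
The initial term contains a site outside the strip. A commutator can therefore be split by the cut only if $2\ell(j+1)\ge d$, that is, if $j\ge\ell/2-1$. It is never split by another cut.

The generator of $\sfM_{u_\nu}^{1/2}\widetilde U(s)^{\otimes k}\sfM_{u_\nu}^{-1/2}$ is $\sfM_{u_\nu}^{1/2}\underline{\widetilde A(s)}\sfM_{u_\nu}^{-1/2}$. The unsplit terms commute with $\sfM_{u_\nu}$ and remain self-adjoint. A split term is conjugated only by the two factors $\Theta$ adjacent to its cut. By Lemma~\ref{lem:copies}(5) with $z=a/2$, the split terms have total norm at most
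\[
Ckr^2\sum_{j\ge\ell/2-1}n^{2(j+1)}\vartheta^j=k\,\caO(r^{-\infty}).
\]
Gr\"onwall's inequality bounds $\|\sfM_{u_\nu}^{1/2}\widetilde U(\Delta)^{\otimes k}\sfM_{u_\nu}^{-1/2}\|$ by $\ep{k\caO(r^{-\infty})}$. Now pass from $\sfM_{u_\nu}$ to $\sfM_{u_{\nu+1}}$ using~\eqref{mono}. After this move, each strip lies between the two cuts of its band. So $(\ep{\iu\Delta B})^{\otimes k}$ is a unitary commuting with $\sfM_{u_{\nu+1}}$, and~\eqref{step} follows.
\end{proof}

\subsection{Widening the collar}

\begin{lemma}\label{lem:half}
With $X,m,L$ as above,
\[
\mu(X,L)\le\tfrac12\max_{i\le L}\mu(X_{(i)},m)+C(s(r)+r)J^{-1/4}.
\]
\end{lemma}
\begin{proof}
We teleport the content of $X$ to $\sfB$ and then cool the system back to its ground state. This entangles $\sfA$ with $\sfB$ across all $J$ bands, which Lemma~\ref{lem:cool} restricts.

Let $\Pi\in\caA_X$ be given by Lemma~\ref{lem:var} with $\xi=rJ^{1/4}$, and let $D$ be its rank. Then
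\begin{equation}\label{rank}
\log D\le4s(r)+rJ^{1/4},\qquad\varpi:=\|\Pi\Omega'\|^2\ge1-\frac{C}{rJ^{1/2}}.
\end{equation}
The subscript $1$ will refer to the state $\Omega_1=\varpi^{-1/2}\Pi\Omega'$. Outside $X$, the marginal of $\Omega'$ is a mixture in which that of $\Omega_1$ has weight $\varpi$. By purity, $\mu(X_{(i)},\cdot)$ is a combination of entropies of sets disjoint from $X$. Since $\log\dim\caK\le Cr^2$, Fannes' bound shows that these quantities differ by at most $CrJ^{-1/2}$ between $\Omega$ and $\Omega_1$. It suffices to prove the lemma for $\mu_1$.

Let $\sfA,\sfB$ have dimension $D$, and let $\Phi$ be maximally entangled between them. Let $E$ project onto a maximally entangled vector of $\operatorname{ran}\Pi\otimes\caH_\sfA$. Then
\[
E(\Omega'\otimes\Phi)=\frac{\sqrt\varpi}{D}\,\psi,
\]
where the unit vector $\psi$ is the product of that entangled vector and of $\Omega_1$ with the content of $X$ moved to $\sfB$.

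Let $I_g=I_\psi(P_i:F_{i+m})$ with $i=b_g+3m$. Write $P=X_{(i)}$, and let $F$ be the complement of $X_{(i+m)}$ in $\caK$. Expanding in entropies, we find
\begin{equation}\label{Ig}
\begin{split}
I_g&=I_1(P\setminus X:F\cup X)\\
&=2S_1(X)-I_1(X:P^c)-I_1(X:F)+I_1(P:F)\\
&\le2S_1(X)-2\mu_1(X,L)+\mu_1(X_{(i)},m).
\end{split}
\end{equation}

Let $\varphi$ be the projection of $\psi^{\otimes k}$ onto the joint spectral subspace
\[
\log\sfM_{3m}\le k\Big(a\sum_gI_g+1\Big),\qquad-\log\Theta_\sfB\ge k(S_1(X)-1).
\]
By Lemma~\ref{lem:copies}(3), $\|\varphi\|\to1$. Both operators commute with $E^{\otimes k}$, so $E^{\otimes k}\varphi=\varphi$, and
\[
\langle(\Omega'\otimes\Phi)^{\otimes k},\varphi\rangle=(\sqrt\varpi/D)^k\|\varphi\|^2.
\]
It follows that $\|(\ep{-tG})^{\otimes k}\varphi\|\ge(2D)^{-k}$ for large $k$. Let $\chi$ be the normalization of this vector. Lemma~\ref{lem:cool} and Jensen's inequality give
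\begin{equation}\label{upper}
\langle\chi,\log\sfM_0\,\chi\rangle\le k\Big(a\sum_gI_g+2\log(2D)+3\Big).
\end{equation}

By Lemma~\ref{lem:copies}(2), the left side is $a\sum_gI_\chi(P_{b_g}:F_{b_g+7m})+\caO(\log k)$. Each of these mutual informations is at least
\begin{equation}\label{AB}
I_\chi(\sfA:\sfB)\ge2S_\chi(\sfB)-2S_\chi(\sfA\sfB).
\end{equation}
Since $G$ does not act on $\sfB$, the vector $\chi$ still satisfies the spectral condition on $\Theta_\sfB$. Hence $S_\chi(\sfB)\ge k(S_1(X)-1)-\caO(\log k)$.

To bound $S_\chi(\sfA\sfB)=S_\chi(\caK)$, decompose $\chi=\sum_T\chi_T$ according to the set $T\subset\{1,\dots,k\}$ of copies that are orthogonal to $\Omega'$. On the other copies, $\chi_T$ is a power of $\Omega'$ times a symmetric vector of the ancillas. The Schmidt rank of $\chi_T$ between the system and the ancillas is thus at most $\poly D^{2|T|}$. Let $\delta=4\log(2D)/(\gamma t)$. By the gap of $G$, the sets with $|T|>\delta k$ have total weight at most $\ep{-\gamma t\delta k}(2D)^{2k}=(2D)^{-2k}$. Pinching by $T$ does not decrease the entropy of the system, so
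\[
S_\chi(\sfA\sfB)\le k\big(\log2+2\delta\log D+o(1)\big).
\]

Insert these bounds and~\eqref{Ig} into~\eqref{upper} and~\eqref{AB}, divide by $kaJ$, and let $k\to\infty$. The terms $2S_1(X)$ cancel, leaving
\[
2\mu_1(X,L)\le\max_{i\le L}\mu_1(X_{(i)},m)+C+C\Big(\delta+\frac1{aJ}\Big)\log(2D).
\]
Lemma~\ref{lem:sub} gives $\delta\le Cr^{-2\eta}$. So $\delta+1/(aJ)\le J^{-1/2}$ for large $r$, and~\eqref{rank} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $m_j=(10J)^j\lceil r^{1-2\eta}\rceil$, and let $j_*$ be the last index with $m_j\le r^{1-\eta}$. Then $j_*\ge c\sqrt{\log r}$. Let $\bar\mu_j$ be the supremum of $\mu(X,m_j)$ over rectangles with sides at most $2r-4m_j$. We have $\bar\mu_0\le8s(r)$, and Lemma~\ref{lem:half} gives
\[
\bar\mu_{j+1}\le\tfrac12\bar\mu_j+C(s(r)+r)J^{-1/4}\qquad(j<j_*).
\]
For $L=\lfloor r^{1-\eta}\rfloor$ and $X$ with sides at most $r$, we conclude that
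\begin{equation}\label{relative}
\mu(X,L)\le\bar\mu_{j_*}\le C\ep{-c\sqrt{\log r}}(s(r)+r).
\end{equation}

The triangle inequality for entropies gives $S(X)\le S(X_{(L)}\setminus X)+\frac12\mu(X,L)$. The collar is a union of at most $Cr/L$ rectangles with sides at most $L$. For large $r$, the term $s(r)$ coming from~\eqref{relative} can be absorbed, and we get
\[
1+\frac{s(r)}r\le C\Big(1+\frac{s(L)}L\Big).
\]
After $\caO(\log\log r)$ iterations the scale is bounded, so $s(r)\le r(\log r)^C$. Inserting this into~\eqref{relative} and decreasing $c$ gives the second claim.
\end{proof}

\appendix

\section{Operators on many copies}\label{app:copies}

We prove Lemma~\ref{lem:copies}. Let $d$ be the dimension of $Z$.

(1) The operator $\Theta_Z$ is the marginal of the maximally mixed state on $\Sym^k(\mathbb C^d\otimes\mathbb C^d)$. Every permutation-invariant density matrix $\varsigma$ on $k$ copies of $Z$ has a purification in that space. As in~\cite{CKR}, this gives
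\begin{equation}\label{universal}
\varsigma\le(k+1)^{d^2}\Theta_Z.
\end{equation}
In particular $\Theta_Z>0$. Since $\Theta_Z$ commutes with all $U^{\otimes k}$, it is a linear combination of the permutations $\pi_Z$ of the copies of $Z$. It is also permutation-invariant. This proves the commutation claims, except when $Z\cup Z'$ is the whole system. In that case, use $\pi_Z=\pi_{Z^c}^{-1}$ on $\Sym^k$. It shows that $\Theta_Z$ agrees there with a permutation-invariant operator on the copies of $Z^c\subset Z'$.

(2) By~\eqref{universal}, the relative entropy of the marginal of $\chi$ with respect to $\Theta_Z$ lies between $0$ and $d^2\log(k+1)$.

(3) Let $\rho$ be the marginal of $\psi$. The operators $\rho^{\otimes k}$ and $\Theta_Z$ commute, and $\rho^{\otimes k}\le\poly\Theta_Z$. Since $\Tr\Theta_Z=1$, the event $\Theta_Z>\ep{\epsilon k}\rho^{\otimes k}$ has probability at most $\ep{-\epsilon k}$. The law of large numbers gives the first claim. For the second, apply~\eqref{universal} to the tensor power of the normalized support projection of $\rho$.

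For the last two items we use the Cauchy-Schwarz inequality
\begin{equation}\label{CS}
\Big\|\sum_iA_i\otimes B_i\Big\|^2\le\Big\|\sum_iA_iA_i^*\Big\|\,\Big\|\sum_iB_i^*B_i\Big\|.
\end{equation}

(4) This is a variant of the operator inequality of Lin, Kim and Hsieh~\cite{LKH}. By symmetry it suffices to move a set $Z$ from $P$ to $Y$. Let $P'=P\setminus Z$ and $Y'=Y\cup Z$, and let $|i\rangle$ run through an orthonormal basis of the $k$ copies of $Z$. Then
\[
M(P',F)^{1/2}M(P,F)^{-1/2}=\sum_i\big(\Theta_{P'}^{-1/2}\langle i|\Theta_P^{1/2}\big)\otimes\big(\Theta_{Y'}^{1/2}|i\rangle\Theta_Y^{-1/2}\big).
\]
By~\eqref{universal}, $\Tr_Z\Theta_P\le\poly\Theta_{P'}$ and $\Tr_Z\Theta_{Y'}\le\poly\Theta_Y$. Now apply~\eqref{CS}.

(5) We first show that, for $A$ acting on $Z$ with $\|A\|\le1$,
\begin{equation}\label{onebody}
\sum_{i=1}^kA^{(i)*}\Theta_ZA^{(i)}\le(k+d^2)\Theta_Z.
\end{equation}
Up to a constant, $\Theta_Z=\int_{\rho\ge0}\rho^{\otimes k}\ep{-\Tr\rho}\dd\rho$, with Lebesgue measure on the cone of positive matrices. The linear map $\rho\mapsto\rho+\epsilon A^*\rho A$ sends this cone into itself. It increases traces by a factor at most $1+\epsilon$, and its Jacobian is $1+\epsilon|\Tr A|^2+\caO(\epsilon^2)$. A change of variables gives
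\[
\int_{\rho\ge0}(\rho+\epsilon A^*\rho A)^{\otimes k}\ep{-\Tr\rho}\dd\rho\le(1+\caO(\epsilon^2))(1+\epsilon)^{k+d^2}\int_{\rho\ge0}\rho^{\otimes k}\ep{-\Tr\rho}\dd\rho.
\]
The first order as $\epsilon\downarrow0$ is~\eqref{onebody}.

By~\eqref{CS} and~\eqref{onebody}, each product in~\eqref{schmidt} satisfies $\|\Xi^{1/2}\underline{A_l\otimes B_l}\,\Xi^{-1/2}\|\le2k\|A\|$ once $k$ exceeds the squared dimensions of $P$ and $Y$. This proves the claim for $\operatorname{Re}z=\frac12$, and for $\operatorname{Re}z=-\frac12$ by taking adjoints. It is clear for $\operatorname{Re}z=0$. The three lines theorem gives the rest. \qed

\section{Fermions}\label{app:fermions}

For fermions, $\caA$ is the CAR algebra and $n$ is the dimension of the on-site Fock space. The operators $h_x,q_x,g_x$ and the state $\omega$ are even. The conditional expectations and Lieb-Robinson bounds are those of~\cite{AM,NSY}, and clustering of even observables follows from them as for spins. The entropy inequalities that we used hold for even states~\cite{AM,Moriya}. All states in Sections~\ref{sec:proof} and~\ref{sec:hall} are even, or may be chosen so, and these sections are unchanged.

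In Section~\ref{sec:entropy}, given $X$, order the sites of $\Lambda$ by increasing layer and apply the Jordan-Wigner transformation. Even operators supported in consecutive layers become spin operators on those layers. Since $\omega$ is even, the spin and fermionic entropies of a union of consecutive layers agree. The fermionic algebra of $X_{(i)}$ is its full spin algebra, so an operator commuting with it acts outside $X_{(i)}$.

The number of sites in a support enters the spin picture only through~\eqref{schmidt}, for even $A$ and a cut between two layers. To obtain it, expand $A=\sum_lc_lB_l$ in the at most $n^{2u}$ Majorana monomials $c_l$ of the inner part of its support. Then $\|B_l\|\le\|A\|$, and $B_l$ has the same parity as $c_l$. Each $c_lB_l$ is a tensor product across the cut, whose factors act on the layers spanned by $A$.

The arguments on $\caK$ thus apply in the spin picture, and their conclusions involve only entropies of consecutive layers. The two recursions for $s(r)$ use other sets, but only through the entropy inequalities for the even state $\omega$.

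\end{document}
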